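# Smooth, Sobolev and distributional exactness for Hörmander complexes, and the $\bar\partial$-equation on Lipschitz pseudoconvex domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ji, Yao and Yu proved that the complex attached to Hörmander's overdetermined systems is exact in $L^2_{\rm loc}$ when there is a suitably convex exhaustion. Under a weaker convexity hypothesis we prove exactness in $C^\infty$, in $H^s_{\rm loc}$ for every real $s$, and in $\mathcal D'$. No ellipticity or constant rank is assumed. This answers a problem of Ji and Yao. On Lipschitz domains satisfying a convexity condition we construct one solution operator that is bounded on all Sobolev spaces up to the boundary. Consequences include a complex Frobenius theorem without constant rank and the extension of Kohn's global regularity theorem to all bounded Lipschitz pseudoconvex domains.

## 1. Introduction

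### 1.1. Setting

Let $M$ be a smooth $n$-manifold and let $A,E$ be complex vector bundles over it, with $\operatorname{rank}A=r$. Let $\rho:A\to\mathbb CTM$ be a smooth bundle map, not necessarily injective. Put $E^j=\Lambda^jA^*\otimes E$, and put $d'\eta=d\eta\circ\rho$ for functions $\eta$.

A *Hörmander complex* is a sequence of first order operators $D:C^\infty(E^j)\to C^\infty(E^{j+1})$ with smooth coefficients such that
$$D^2=0,\qquad D(\eta u)=\eta Du+d'\eta\wedge u,$$
and such that the images $p_1,\dots,p_r$ under $\rho$ of any local frame of $A$ satisfy
$$[p_j,\bar p_k]=\sum_l d_{jk}^lp_l-\sum_l e_{jk}^l\bar p_l\quad\text{with smooth }d_{jk}^l,\ e_{jk}^l.\tag{H}$$
A form $u$ is *closed* if $Du=0$.

The complex $(\mathcal P_q)$ of [JYY], under the assumptions (A1)–(A3) made there, is an example with $A$ and $E$ trivial. Other examples are the Dolbeault complex, the leafwise Dolbeault complex of a foliation by complex manifolds, and the Treves complex of any involutive subbundle $\mathcal V\subset\mathbb CTM$ satisfying (H). Such a $\mathcal V$ is called *Levi flat* if $\mathcal V+\overline{\mathcal V}$ has constant rank.

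A *Hessian* assigns to each real $\varphi\in C^2$ a Hermitian form $Q_\varphi$ on $A$ which locally is Hörmander's form
$$Q_\varphi(\zeta)=\operatorname{Re}\sum_{j,k}\Big(p_j\bar p_k\varphi+\sum_le_{jk}^l\bar p_l\varphi\Big)\zeta_j\bar\zeta_k$$
for some choice of coefficients in (H), independent of $\varphi$. Expressions of this type are preserved by changes of frame and can be glued by partitions of unity, so Hessians exist. They satisfy
$$Q_{\chi(\varphi)}=\chi'(\varphi)Q_\varphi+\chi''(\varphi)|d'\varphi|^2.\tag{1}$$

Let $1\le q\le r$. We call $\varphi$ *$q$-convex* if, for some Hessian, the restriction of $Q_\varphi$ to $\ker d'\varphi_x\subset A_x$ has at most $q-1$ nonpositive eigenvalues at every $x$. Given a Hermitian metric on $A$, we write $\lambda_q(Q)$ for the sum of the $q$ smallest eigenvalues of $Q$. It is the minimum of the traces of $Q$ on $q$-dimensional subspaces, so it is superadditive in $Q$.

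### 1.2. Previous results

Hörmander [H1] introduced these systems and proved existence theorems for them. Ji, Yao and Yu [JYY, Theorem 3.1] proved exactness in degree $q$ in $L^2_{\rm loc}$, assuming an exhaustion function with $Q_\varphi\ge0$ and $\operatorname{rank}Q_\varphi\ge r-q+1$. Such a function is $q$-convex.

For Levi flat structures, Ji and Yao [JY1, Theorem 1.1] weakened the hypothesis to $q$-convexity. Their conclusion is again in $L^2_{\rm loc}$, with smooth solvability in the elliptic case. In November 2026 they asked whether a $q$-convex exhaustion implies smooth solvability of the leafwise $\bar\partial$-equation [JY2, Problem 1]. Known cases include families of domains in $\mathbb C^N$ with a uniform plurisubharmonic exhaustion [GK], and certain real analytic or embedded foliations of codimension one [MT].

For $\bar\partial$ on a bounded pseudoconvex domain with smooth boundary, Kohn [K] proved solvability in $C^\infty(\overline\Omega)$ and in each $H^s(\Omega)$, $s\ge0$, with an operator depending on $s$. Chakrabarti and Harrington [CH] proved $H^1$ solvability for $C^{1,1}$ boundary. The Lipschitz case is listed as open, already for $s=1$, in [S, Problem 3]. Operators that work for all $s$ at once are known on special classes such as strongly pseudoconvex domains [SY, Y]. Ehsani [Eh] studies the corresponding question on smooth weakly pseudoconvex domains.

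### 1.3. New results

**Theorem A.** *Let $D$ be a Hörmander complex on a manifold $M$ with a $q$-convex $C^2$ exhaustion function. Let $\mathcal F$ be $C^\infty$, $\mathcal D'$, or $H^s_{\rm loc}$ for some $s\in\mathbb R$. Then for $q'\ge q$, every closed $f\in\mathcal F(M,E^{q'})$ equals $Du$ for some $u\in\mathcal F(M,E^{q'-1})$.*

The case $s=0$ contains the exactness theorems of [JYY] and [JY1] quoted above (see Remark 2). The case $\mathcal F=C^\infty$ answers [JY2, Problem 1] affirmatively.

A *Lipschitz domain* means an open set $\Omega\Subset M$ which, near each boundary point, is the region above a Lipschitz graph in some chart. Let $H^s(\Omega)$ be the space of restrictions to $\Omega$ of $H^s_{\rm loc}(M)$, and let $H^{-\infty}(\Omega)=\bigcup_sH^s(\Omega)$. Recall that $\bigcap_sH^s(\Omega)=C^\infty(\overline\Omega)$.

**Theorem B.** *Let $D$ be a Hörmander complex and $\Omega$ a Lipschitz domain. Suppose that, for some Hessian and some smooth Hermitian metric on $A$, there are*

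- *a function $\varphi\in C^\infty(M)$ with $\lambda_q(Q_\varphi)>0$ on $\overline\Omega$, and*
- *a smooth exhaustion function $\psi$ of $\Omega$ with $\lambda_q(Q_\psi)\ge0$.*

*Then there is a linear map $G:H^{-\infty}(\Omega,E^q)\to H^{-\infty}(\Omega,E^{q-1})$ such that $DGf=f$ for all closed $f$, and such that $G$, $DG$ and $GD$ are bounded on $H^s(\Omega)$ for every $s\in\mathbb R$.*

Taking $A=T^{0,1}M$, with the Levi form as Hessian, gives the following answer to [S, Problem 3].

**Corollary C.** *Let $\Omega$ be a relatively compact pseudoconvex Lipschitz domain in a Stein manifold, and let $q\ge1$. There is one linear operator solving $\bar\partial u=f$ for closed $(p,q)$-forms which is bounded on $H^s(\Omega)$ for every real $s$. In particular it preserves $C^\infty(\overline\Omega)$. There is also a projection onto the holomorphic functions, namely $I-G\bar\partial$, which is bounded on every $H^s(\Omega)$.*

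The Bergman projection can fail to have this last property even on smooth domains [Ba].

**Corollary D.** *Every involutive subbundle $\mathcal V\subset\mathbb CTM$ satisfying (H) is locally integrable. Every point has a basis of neighbourhoods on which the Treves complex is exact in all positive degrees, in $C^\infty$, $H^s_{\rm loc}$ and $\mathcal D'$.*

Local integrability is Nirenberg's theorem [N] when $\mathcal V+\overline{\mathcal V}$ has constant rank. It is also classical in the real analytic case and, through condition (P), in rank one [BCH]. To my knowledge the general case is new. The smooth Poincaré lemma of [JYY, Corollary 3.2] also assumes constant rank.

The main step is the following principle, which holds for arbitrary first order complexes. Throughout, $\|\cdot\|$ is the $L^2$ norm for a fixed smooth density and fixed smooth bundle metrics on $M$.

**Theorem E.** *Let $E^{q-1}\xrightarrow{D}E^q\xrightarrow{D}E^{q+1}$ be any complex of first order operators with smooth coefficients between vector bundles on $M$. Let $\Omega$ be a Lipschitz domain, let $\varphi\in C^\infty(M,\mathbb R)$, and put $D_t=e^{-t\varphi}De^{t\varphi}$. Assume:*

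**(L)** *There is $\varepsilon(t)\to0$ as $t\to\infty$ such that, for all large $t$, each $f\in L^2(\Omega,E^q)$ with $D_tf\in L^2(\Omega)$ can be written as*
$$f=D_tu+w,\qquad\|u\|\le\varepsilon(t)\|f\|,\qquad\|w\|\le\varepsilon(t)\|D_tf\|.$$

*Then the conclusion of Theorem B holds.*

**Method and credit.** Section 2 verifies (L) by Hörmander's $L^2$ method [H1, H2], as in [JYY]. The idea of absorbing commutators by a large weight is Kohn's [K]. We do not differentiate an $L^2$ solution, however. We apply the $L^2$ solution operator separately to each dyadic frequency block of $f$. The blocks come from Rychkov's one-sided Littlewood–Paley decomposition [R], whose extension operator was applied to $\bar\partial$ in [SY, Y]. They use only values of $f$ inside $\Omega$, so no boundary terms occur. A Mittag-Leffler argument for operators then removes the dependence on $s$.

## 2. Convexity and the $L^2$ estimate

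The choice of metric in the next lemma goes back to Andreotti and Vesentini [AV].

**Lemma 1.** *If $M$ has a $q$-convex $C^2$ exhaustion function, then there are a smooth exhaustion function $\varphi$ and a smooth Hermitian metric on $A$ with $\lambda_q(Q_\varphi)>0$ on $M$.*

*Proof.* At a point $x$, $q$-convexity of $\varphi$ is equivalent to:
$$Q_\varphi+\kappa|d'\varphi|^2\text{ has at least }r-q+1\text{ positive eigenvalues for large }\kappa.\tag{2}$$
Indeed, let $Q_\varphi$ be positive on a subspace $W\subset\ker d'\varphi_x$ of codimension at most $q-1$ in that kernel. If $d'\varphi_x=0$, this is (2). Otherwise take $v\notin\ker d'\varphi_x$; the form in (2) is positive on $W\oplus\mathbb Cv$ for large $\kappa$. The converse follows by intersecting a positive subspace with the kernel.

The property in (2) is open in $x$ and monotone in $\kappa$, so one $\kappa$ works on each compact set. By (1), after composing $\varphi$ with a sufficiently convex increasing function, $Q_\varphi$ has at least $r-q+1$ positive eigenvalues everywhere.

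Use a background metric $h_0$ to view $Q_\varphi$ as an endomorphism. Its eigenvalues $\mu_1\le\dots\le\mu_r$ satisfy $\mu_q>0$. Let $Q_-\ge0$ be its negative part. For the continuous metric $h_0((I+q\mu_q^{-1}Q_-)\cdot,\cdot)$, the nonnegative eigenvalues are unchanged and the negative ones exceed $-\mu_q/q$. Hence $\lambda_q(Q_\varphi)>0$. This persists under sufficiently fine smooth approximation of the metric in $C^0$ and of $\varphi$ in $C^2$. ∎

**Remark 2.** For a Levi flat $\mathcal V$, [JY1] imposes the convexity condition only on the set $\mathcal K_\varphi$ where $d\varphi$ annihilates $\mathcal V\cap\overline{\mathcal V}$. This implies our condition. Let $X$ be the gradient of $\varphi$ along the real subbundle underlying $\mathcal V\cap\overline{\mathcal V}$, so that $X\varphi\ge0$, with strict inequality off $\mathcal K_\varphi$. For smooth $\mu\ge0$, the map $\Phi\mapsto Q_\Phi+\mu(X\Phi)h_0$ is another Hessian: add $\mu(h_0)_{jk}X$ to both sums in (H). Near any given point, (2) holds for this Hessian once $\mu$ is large. A partition of unity gives a global $\mu$.

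**Proposition 3.** *Under the hypotheses of Theorem B, (L) holds with $\varepsilon(t)=Ct^{-1/2}$.*

*Proof.* **Step 1: compactly supported forms.** Let $\Phi$ be a smooth real function on an open subset of $\Omega$. Put $D_\Phi=e^{-\Phi}De^\Phi$, with formal adjoint $D_\Phi^*$. We claim that smooth $q$-forms $v$ with compact support in that subset satisfy
$$\int(\lambda_q(Q_\Phi)-C_0)|v|^2\le\|D_\Phi v\|^2+\|D_\Phi^*v\|^2,\tag{3}$$
with $C_0$ independent of $\Phi$.

First work in orthonormal frames of $A$ and $E$. Let $\theta^j$ be the dual frame of $A^*$ and $\iota_j$ the adjoint of $\theta^j\wedge$. Put $Z_j=p_j+(p_j\Phi)$. Then $D_\Phi$ differs from $D^\circ=\sum\theta^j\wedge Z_j$ by a zero order term independent of $\Phi$. The anticommutation relations give
$$\|D^\circ v\|^2+\|D^{\circ*}v\|^2=\sum_j\|Z_jv\|^2+\sum_{j,k}([Z_j,Z_k^*]\iota_kv,\iota_jv).$$
We have $Z_k^*=-\bar p_k+(\bar p_k\Phi)+\beta_k$, with $\beta_k$ smooth and independent of $\Phi$. Therefore
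$$[Z_j,Z_k^*]=-[p_j,\bar p_k]+(p_j\bar p_k\Phi)+(\bar p_kp_j\Phi)+(p_j\beta_k).$$
Applying (H) to the first and third terms gives
$$[Z_j,Z_k^*]=2\Big(p_j\bar p_k\Phi+\sum_le_{jk}^l\bar p_l\Phi\Big)-\sum_ld_{jk}^lZ_l-\sum_le_{jk}^lZ_l^*+\beta_{jk},$$
with $\beta_{jk}$ independent of $\Phi$.

Take real parts. Diagonalizing $Q_\Phi$ pointwise shows that the first term contributes at least $2\int\lambda_q(Q_\Phi)|v|^2$. After moving $Z_l^*$ to the other side of the inner product, the other terms are bounded by $C\|v\|(\|v\|+\sum\|Z_lv\|)$. This is at most $\sum\|Z_lv\|^2+C'\|v\|^2$. Since also
$$\|D^\circ v\|^2+\|D^{\circ*}v\|^2\le2\|D_\Phi v\|^2+2\|D_\Phi^*v\|^2+C\|v\|^2,$$
we obtain (3) locally.

Now apply the local estimate to $\chi_\alpha v$, for a finite partition $\sum\chi_\alpha^2=1$ near $\overline\Omega$, and sum. The cross terms cancel because $\sum\chi_\alpha d\chi_\alpha=0$. This proves (3).

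**Step 2: removing the support condition.** Replacing $\psi$ by $\psi+\varphi$, we may assume that $\lambda_q(Q_\varphi)$ and $\lambda_q(Q_\psi)$ are both at least $c>0$ on $\Omega$. On $\Omega_\nu=\{\psi<\nu\}\Subset\Omega$ put $h=\nu-\psi$ and $\Phi=t\varphi+h^{-2}$. By (1), for $t\ge2C_0/c$,
$$\lambda_q(Q_\Phi)-C_0\ge ct/2+2ch^{-3}.$$

Suppose $v,D_\Phi v,D_\Phi^*v\in L^2(\Omega_\nu)$. By Friedrichs' mollifier lemma, (3) applies to $\eta v$ for every Lipschitz $\eta$ with compact support in $\Omega_\nu$. Put $\eta_\delta=\min(1,h/\delta)$, take $\eta=(\eta_\delta-\delta')_+$, and let $\delta'\to0$. We get
$$\int\Big(\frac{ct}2+\frac{2c}{h^3}\Big)\eta_\delta^2|v|^2\le2\|D_\Phi v\|^2+2\|D_\Phi^*v\|^2+C_\nu\int_{h<\delta}\frac{\eta_\delta^2}{h^2}|v|^2.$$
For small $\delta$ the last term is absorbed on the left. Letting $\delta\to0$ yields
$$\|v\|^2\le\varepsilon^2\big(\|D_\Phi v\|^2+\|D_\Phi^*v\|^2\big),\qquad\varepsilon^2=4/(ct).\tag{4}$$

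**Step 3: the decomposition.** We use the standard Hilbert space lemma [H2, §1.1]. It states that for closed densely defined operators with $ST=0$, the estimate $\|v\|^2\le\varepsilon^2(\|Sv\|^2+\|T^*v\|^2)$ on $\operatorname{Dom}S\cap\operatorname{Dom}T^*$ implies that every $F\in\ker S$ equals $Tu$ with $\|u\|\le\varepsilon\|F\|$. By (4) it applies to the maximal extensions of $D_\Phi$ on $L^2(\Omega_\nu)$.

Given $f$ as in (L), let $F=e^{-1/h^2}f$, and let $w_\nu$ be the component of $F$ orthogonal to $\ker S$. Then $T^*w_\nu=0$, so (4) gives $\|w_\nu\|\le\varepsilon\|D_\Phi F\|\le\varepsilon\|D_tf\|$. Also $F-w_\nu=D_\Phi u_\nu$ with $\|u_\nu\|\le\varepsilon\|f\|$. Thus
$$f=D_t(e^{1/h^2}u_\nu)+e^{1/h^2}w_\nu\quad\text{on }\Omega_\nu.$$
As $\nu\to\infty$, $e^{1/h^2}\to1$ locally uniformly on $\Omega$. Extend $u_\nu$ and $w_\nu$ by zero and take weak limits along a subsequence. This gives (L). ∎

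Theorem B therefore follows from Theorem E, which we prove in Sections 3–5.

## 3. A one-sided Littlewood–Paley decomposition

### 3.1. Norms and commutators

Write $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$. For $t\ge1$ put $\|F\|_{s,t}=\|\langle\xi/t\rangle^s\hat F\|$ on $\mathbb R^n$. Multiplication by a fixed function in $C_c^\infty$ and localized changes of coordinates are bounded in these norms uniformly in $t$. This follows from the chain rule for integers $s\ge0$, and then by duality and interpolation.

A finite partition of unity defines these norms for sections supported in a fixed compact neighbourhood of $\overline\Omega$. We use the same symbol for the quotient norms on $H^s(\Omega)$, and put $\|\cdot\|_s=\|\cdot\|_{s,1}$. The ratio $\|f\|_s/\|f\|_{s,t}$ lies between $1$ and $t^s$. The space $C^\infty(\overline\Omega)$ is dense in each $H^s(\Omega)$.

In Sections 3 and 4, constants are independent of $t$ and $k$, and are uniform when the Sobolev exponents stay bounded. We write $\operatorname{Op}(\omega)$ for the Fourier multiplier with symbol $\omega$.

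**Lemma 4.** *Let $L_t=\sum c_j\partial_j+c_0+tc$, with matrix coefficients in $C_c^\infty(\mathbb R^n)$. Let $\omega$ be a smooth scalar function with*
$$|\omega(\xi)|+(t+|\xi|)|\nabla\omega(\xi)|\le B\langle\xi/t\rangle^\tau.$$
*Then $\operatorname{Op}(\omega)$ and $[L_t,\operatorname{Op}(\omega)]$ have norm at most $CB$ from $\|\cdot\|_{\sigma+\tau,t}$ to $\|\cdot\|_{\sigma,t}$.*

*Proof.* The claim for $\operatorname{Op}(\omega)$ is clear. On the Fourier side, the kernel of the commutator is bounded for every $N$ by
$$C_N\langle\xi-\eta\rangle^{-N}(t+|\eta|)\,|\omega(\xi)-\omega(\eta)|.$$
For $\eta'$ on the segment from $\eta$ to $\xi$, Peetre's inequality gives $(\langle\eta'/t\rangle/\langle\eta/t\rangle)^{\pm1}\le2\langle\xi-\eta\rangle$. By the mean value theorem, the kernel multiplied by $\langle\xi/t\rangle^\sigma\langle\eta/t\rangle^{-\sigma-\tau}$ is therefore at most $CB\langle\xi-\eta\rangle^{-n-1}$. Young's inequality finishes the proof. ∎

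### 3.2. One-sided multipliers

The following construction is a variant of Rychkov's [R]. Let $\Gamma=[0,\infty)^n$. Call $\omega$ *one-sided* if $\omega(\xi)=\int e^{iy\cdot\xi}\mu(y)\,dy$ for a Schwartz function $\mu$ supported in $\Gamma$. Then
$$\operatorname{Op}(\omega)F(x)=\int_\Gamma F(x+y)\mu(y)\,dy.$$
Linear combinations, products and dilates of one-sided symbols are one-sided.

The function $\gamma(z)=\exp(-\sqrt z\,e^{-1/\sqrt z})$ is holomorphic in $\operatorname{Re}z>0$ and smooth on the closed half-plane. There it decays rapidly together with all its derivatives, and $\gamma-1$ vanishes to infinite order at $0$. By the Paley–Wiener theorem, $g(\xi)=\prod_j\gamma(-i\xi_j)$ is one-sided. Moreover $g-1$ is flat at $0$.

Put $g_{-1}=0$, and for $k\ge0$ put $g_k(\xi)=g(2^{-k}\xi/t)$ and
$$a_k=g_k-g_{k-1},\qquad b_k=3(g_k+g_{k-1})-2(g_k^2+g_kg_{k-1}+g_{k-1}^2).$$
These symbols are one-sided, and
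$$\sum_{k=0}^Na_kb_k=3g_N^2-2g_N^3\longrightarrow1\quad\text{pointwise and boundedly.}\tag{5}$$
For $k\ge1$, both $a_k$ and $b_k$ are fixed Schwartz functions, flat at $0$, evaluated at $2^{-k}\xi/t$. For $k=0$ they are fixed Schwartz functions of $\xi/t$. Hence, for $\omega_k=a_k$ or $b_k$ and every real $\tau$,
$$|\omega_k|+(t+|\xi|)|\nabla\omega_k|\le C_\tau2^{-k\tau}\langle\xi/t\rangle^\tau.\tag{6}$$

### 3.3. Localization

Since $\Omega$ is Lipschitz, each point of $\overline\Omega$ has an arbitrarily small chart $U\subset\mathbb R^n$ such that
$$(x+\Gamma)\cap U\subset\Omega\quad\text{for all }x\in\Omega\cap U.\tag{7}$$
At a boundary point, make a linear change of coordinates so that $\Gamma$ is a narrow cone pointing into $\Omega$.

Choose finitely many such charts $U_\alpha$, with trivializations of the bundles. Choose real smooth functions $\chi_\alpha$, each supported in a closed coordinate cube in $U_\alpha$, with $\sum\chi_\alpha^2=1$ near $\overline\Omega$. Let $\tilde\chi_\alpha\in C_c^\infty(U_\alpha)$ equal $1$ on that cube. On each of the bundles define, componentwise,
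$$T_{\alpha k}=\tilde\chi_\alpha\operatorname{Op}(a_k)\chi_\alpha,\qquad S_{\alpha k}=\chi_\alpha\operatorname{Op}(b_k)\tilde\chi_\alpha.$$

The function $\operatorname{Op}(a_k)\chi_\alpha F$ is supported in $\operatorname{supp}\chi_\alpha-\Gamma$. The operator $\chi_\alpha\operatorname{Op}(b_k)$ uses only values on $\operatorname{supp}\chi_\alpha+\Gamma$. These two sets meet inside the cube, where $\tilde\chi_\alpha=1$. Thus $S_{\alpha k}T_{\alpha k}=\chi_\alpha\operatorname{Op}(a_kb_k)\chi_\alpha$.

**Lemma 5.** *Fix $\alpha$. Let $(B_k)$ be $(T_{\alpha k})$ or $(S_{\alpha k})$, or the family of commutators of one of these with $D_t$ or with $D$. Then $B_k$ induces an operator $H^{-\infty}(\Omega)\to C^\infty(\overline\Omega)$, and on $\Omega$, for all real $s$ and $\sigma$,*
$$\|B_kf\|_{\sigma,t}\le C2^{k(\sigma-s)}\|f\|_{s,t},\tag{8}$$
$$\sum_k4^{ks}\|B_kf\|^2\le C\|f\|_{s,t}^2,\qquad\Big\|\sum_kB_kv_k\Big\|_{s,t}^2\le C\sum_k4^{ks}\|v_k\|^2.\tag{9}$$
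*Moreover $\sum_{\alpha,k}S_{\alpha k}T_{\alpha k}f=f$ in $H^s(\Omega)$ for every $f\in H^s(\Omega)$.*

*Proof.* By (7), if a distribution $F$ on $M$ vanishes in $\Omega$, so do $T_{\alpha k}F$ and $S_{\alpha k}F$. The same holds for the commutators, since differential operators are local. So $(B_kF)|_\Omega$ depends only on $F|_\Omega$.

It now suffices to prove the estimates on $\mathbb R^n$. They pass to $\Omega$ by taking infima over extensions of $f$ and by extending each $v_k$ by zero.

Estimate (8) follows from (6) and Lemma 4, because the commutator of $D_t$ with a cutoff is a multiplication operator independent of $t$.

For (9), write $F=\sum_{l\ge0}F_l$ with $\hat F_l$ supported where $2^l\le\langle\xi/t\rangle<2^{l+1}$. Using (8) with $\sigma=0$ and with $s\pm1$ in place of $s$ gives
$$2^{ks}\|B_kF_l\|\le C2^{-|k-l|}\|F_l\|_{s,t}.$$
Young's inequality for sequences gives the first estimate in (9). The adjoints $B_k^*$ also satisfy (8) on $\mathbb R^n$, so the second estimate follows by duality. The last assertion follows from (5). ∎

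We call the families in Lemma 5 *dyadic*. By (9), if $(B_k)$ and $(B'_k)$ are dyadic and the $Y_k$ are any bounded operators on $L^2(\Omega)$, then
$$\Big\|\sum_kB_kY_kB'_{k+\nu}f\Big\|_{s,t}\le C2^{|s||\nu|}\sup_k\|Y_k\|\;\|f\|_{s,t}\qquad(\nu\in\mathbb Z).\tag{10}$$
Terms with a negative index are taken to be zero.

## 4. Sobolev estimates with a large parameter

**Proposition 6.** *Assume the hypotheses of Theorem E. For each integer $m\ge1$ and all sufficiently large $t$, there is a linear operator $G_t$ on $H^{-m}(\Omega,E^q)$ such that $DG_tf=f$ for closed $f$, and*
$$\|e^{-t\varphi}G_tf\|_s+\|e^{-t\varphi}DG_tf\|_s\le C_mt^{|s|}\|e^{-t\varphi}f\|_s\qquad(|s|\le m).\tag{11}$$
*The operator $G_tD$ also extends from smooth sections to a bounded operator on $H^s(\Omega)$ for $|s|\le m$.*

*Proof.* Write $\varepsilon=\varepsilon(t)\le1$. Let $\pi$ be the orthogonal projection onto $\ker D_t$ in $L^2(\Omega,E^q)$. Let $Kf$ be the solution of $D_tu=\pi f$ of least norm, which exists by (L).

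Condition (L) also gives $\|f-\pi f\|\le\varepsilon\|D_tf\|$. So $K'D_tf=f-\pi f$ defines a bounded operator on the range of $D_t$. Extend it by continuity, and by zero on the orthogonal complement. Then
$$\|K\|,\|K'\|\le\varepsilon,\qquad f=D_tKf+K'D_tf\quad\text{whenever }f,D_tf\in L^2(\Omega).\tag{12}$$
The operators $D_tK$, $KD_t$ and $K'D_t$ have $L^2$ norm at most $1$ on their domains.

Abbreviate $S=S_{\alpha k}$, $T=T_{\alpha k}$, $\dot S=[D_t,S]$ and $\dot T=[D_t,T]$. With sums over $\alpha$ and $k$, define
$$\mathcal K=\sum SKT,\qquad R=\sum\big(SK'\dot T-\dot SKT\big).$$
By (10), both operators have norm at most $C_m\varepsilon$ for $\|\cdot\|_{s,t}$, $|s|\le m$.

Since $D_t^2=0$, we have $\dot TD_t=-D_t\dot T$. Hence
$$\begin{aligned}D_t\mathcal K&=\sum\big(\dot SKT+S(D_tK)T\big),\\ \mathcal KD_t&=\sum\big(S(KD_t)T-SK\dot T\big),\\ RD_t&=\sum\big(-S(K'D_t)\dot T-\dot S(KD_t)T+\dot SK\dot T\big).\end{aligned}$$
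There are no boundary terms, because $S$ and $T$ act on $H^{-\infty}(\Omega)$ independently of the choice of extension. By (10), these three operators have norm at most $C_m$ for $\|\cdot\|_{s,t}$, $|s|\le m$.

Suppose $f\in H^{-m}(\Omega)$ and $D_tf=0$. Then $Tf$ is smooth on $\overline\Omega$ and $D_tTf=\dot Tf$. So (12) gives $D_tKTf=Tf-K'\dot Tf$. Using $\sum ST=I$, we obtain
$$D_t\mathcal Kf=f-Rf.\tag{13}$$
In particular $R$ preserves $\ker D_t$.

Take $t$ so large that $C_m\varepsilon\le1/2$. The Neumann series for $(I-R)^{-1}$ converges on every $H^s(\Omega)$ with $|s|\le m$, and it preserves $\ker D_t$. Put $\tilde G=\mathcal K(I-R)^{-1}$. By (13), $D_t\tilde Gf=f$ whenever $D_tf=0$.

The operators $\tilde G$, $D_t\tilde G$ and $\tilde GD_t=\mathcal KD_t+\tilde G(RD_t)$ are bounded for $\|\cdot\|_{s,t}$ uniformly in $t$. Passing to $\|\cdot\|_s$ costs a factor $t^{|s|}$. Thus $G_t=e^{t\varphi}\tilde Ge^{-t\varphi}$ has the required properties. ∎

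## 5. One operator for all Sobolev spaces

In this section the Littlewood–Paley operators are taken with $t=1$. For an operator $X$ defined on sections smooth on $\overline\Omega$, let $|X|_m$ be the supremum of its $H^s(\Omega)$ operator norms over $|s|\le m$. If this is finite, we extend $X$ to those spaces by continuity.

For $m\ge1$, let $\mathcal B_m$ be the Banach space of operators from sections of $E^q$ to sections of $E^{q-1}$ with
$$N_m(X):=|X|_m+|DX|_m+|XD|_m<\infty.$$
Put $\mathcal B_\infty=\bigcap_m\mathcal B_m$. For $X\in\mathcal B_1$, the extensions of $DX$ and $XD$ to $L^2$ agree with the actual compositions, by continuity in $H^{-1}$. The operator identities below can therefore be read on $L^2$.

**Lemma 7.** *Every $X\in\mathcal B_{m+1}$ is a limit in the norm $N_m$ of elements of $\mathcal B_\infty$.*

*Proof.* Put $W_k=\sum_\alpha S_{\alpha k}T_{\alpha k}$ and $X_\nu=\sum_kW_kXW_{k+\nu}$ for $\nu\in\mathbb Z$. For smooth $f$, (8) gives $\|W_kXW_lf\|\le C2^{-k-l}\|f\|_2$. So the double series converges absolutely, and $Xf=\sum_\nu X_\nu f$. We have
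$$\begin{aligned}DX_\nu&=\sum_k\big([D,W_k]XW_{k+\nu}+W_k(DX)W_{k+\nu}\big),\\ X_\nu D&=\sum_k\big(W_k(XD)W_{k+\nu}-W_kX[D,W_{k+\nu}]\big).\end{aligned}$$
Both $W_k$ and $[D,W_k]$ are finite sums of products of two dyadic families. So each of $X_\nu$, $DX_\nu$ and $X_\nu D$ is a finite sum of operators
$$\sum_kB^1_k\,\big(B^2_kYB^3_{k+\nu}\big)\,B^4_{k+\nu},$$
where the $B^i$ are dyadic and $Y$ is $X$, $DX$ or $XD$.

Since $Y$ is bounded on $H^{m+1}$ and on $H^{-m-1}$, (8) shows that the middle factor has $L^2$ norm at most $C2^{-(m+1)|\nu|}$. By (10), the displayed operator has $H^s$ norm at most $C_s2^{(|s|-m-1)|\nu|}$, for *every* real $s$. Thus $X_\nu\in\mathcal B_\infty$ and $N_m(X_\nu)\le C2^{-|\nu|}$. The finite sums $\sum_{|\nu|\le N}X_\nu$ give the approximation. ∎

**Proof of Theorem E.** We construct $G^{(m)}\in\mathcal B_{m+1}$, for $m\ge1$, with
$$DG^{(m)}D=D,\qquad N_m(G^{(m+1)}-G^{(m)})\le2^{-m}.$$
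Proposition 6 provides $G^{(1)}$. Given $G^{(m)}$, it also provides $J\in\mathcal B_{m+2}$ with $DJD=D$. Put $P=JD$ and $\Pi=DJ$. Then
$$DP=D,\qquad\Pi D=D,\qquad PG^{(m)}\Pi=J\Pi.$$
For $Y\in\mathcal B_\infty$ define
$$G^{(m+1)}=Y-PY\Pi+J\Pi.$$
Then
$$DG^{(m+1)}=DY-(DY)\Pi+\Pi,\qquad G^{(m+1)}D=YD-P(YD)+P.$$
So $G^{(m+1)}\in\mathcal B_{m+2}$ and $DG^{(m+1)}D=D$.

Put $X=Y-G^{(m)}$. The difference $\Delta=G^{(m+1)}-G^{(m)}$ satisfies
$$\Delta=X-PX\Pi,\qquad D\Delta=DX-(DX)\Pi,\qquad\Delta D=XD-P(XD).$$
Hence $N_m(\Delta)\le C_JN_m(X)$, with $C_J$ independent of $Y$. By Lemma 7 we can choose $Y$ so that this is at most $2^{-m}$.

For each $m$, a tail of the sequence converges in $\mathcal B_m$. The limit $G$ lies in $\mathcal B_\infty$, and $DGD=D$ on $H^{-\infty}(\Omega)$ by continuity. Finally, by Proposition 6 every closed $f\in H^{-\infty}(\Omega,E^q)$ equals $Du$ for some $u\in H^{-\infty}(\Omega)$. So $DGf=DGDu=f$. ∎

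This proves Theorem B and Corollary C. Applying the projection $I-GD$ to smooth approximations also shows:

**(∗)** *Closed sections in $C^\infty(\overline\Omega,E^{q-1})$ are dense among the closed sections in $H^s(\Omega,E^{q-1})$, for every real $s$.*

## 6. Proof of Theorem A

A $q$-convex function is $q'$-convex for $q'\ge q$, so it suffices to treat degree $q$. Take $\varphi$ and the metric from Lemma 1, and put $M_c=\{\varphi<c\}$. If $c$ is a regular value, then $M_c$ satisfies the hypotheses of Theorem B with $\psi=-\log(c-\varphi)$, by (1). Propositions 3 and 6 therefore apply to $M_c$ with the weight $\varphi$.

**Lemma 8.** *Let $a<b<c$ be regular values, let $v$ be a closed $(q-1)$-form on $M_b$, and let $\epsilon>0$.*

1. *If $v\in H^s_{\rm loc}(M_b)$, there is a closed $\tilde v\in C^\infty(\overline{M_c})$ with $\|\tilde v-v\|_{H^s(M_a)}<\epsilon$.*
2. *If $v\in\mathcal D'(M_b)$, there is a closed $\tilde v\in H^{-\infty}(M_c)$ with $\tilde v-v\in L^2(M_a)$ and $\|\tilde v-v\|_{L^2(M_a)}<\epsilon$.*

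*Proof.* Work on $\Omega=M_c$. Adding a constant to $\varphi$, assume that $a=-\delta<0<b$. Choose $\eta\in C_c^\infty(M_b)$ equal to $1$ near $\{\varphi\le0\}$. The closed form
$$f=D(\eta v)=d'\eta\wedge v$$
has compact support in $\{0<\varphi<b\}$. Let $\zeta\in C_c^\infty(\{0<\varphi<b\})$ equal $1$ near that support. The functions $e^{-t\varphi}\zeta$, $t\ge1$, are bounded in $C_c^\infty$.

In both cases we solve $Du=f$ with $u$ small on $M_a$. Then $\eta v-u$ is closed and close to $v$ on $M_a$.

(1) Here $f\in H^s(\Omega)$. Put $u=G_tf$, with $m\ge|s|$. By (11), $\|e^{-t\varphi}u\|_s\le Ct^{|s|}$. Near $\overline{M_a}$, the function $e^{t\varphi}$ and all its derivatives decay exponentially in $t$. So $u\to0$ in $H^s(M_a)$ as $t\to\infty$. Now apply (∗) to $\eta v-u$.

(2) Here $f\in H^{-\sigma}(\Omega)$ for some $\sigma>0$. We use larger weights at higher frequencies. Choose $\kappa>0$ and then an integer $m$ such that
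$$\kappa\sigma<\delta,\qquad\kappa(m-\sigma)>c+1.$$
Cutting off the Fourier transform at $|\xi|=e^{\kappa k}$ in charts gives smooth forms $f_k$, $k\ge0$, with
$$\|f_k\|\le Ce^{\kappa\sigma k},\qquad\|f_k-f\|_{-m}\le Ce^{-\kappa(m-\sigma)k}.$$
Let $t$ be large enough for Proposition 6, and put $t_k=t+k$. Define
$$F_{-1}=0,\qquad F_k=DG_{t_k}(\zeta f_k),\qquad u_k=G_{t_k}(F_k-F_{k-1}).$$
Each $F_k$ is closed, so $Du_k=F_k-F_{k-1}$. Also $F_k-f=DG_{t_k}(\zeta(f_k-f))$. By (11), with constants independent of $t$ and $k$,
$$\|e^{-t_k\varphi}F_k\|\le Ce^{\kappa\sigma k},\qquad\|e^{-t_k\varphi}(F_k-f)\|_{-m}\le Ct_k^me^{-\kappa(m-\sigma)k}.$$
Since $t_k-t_{k-1}=1$, both bounds also hold for $e^{-t_k\varphi}(F_k-F_{k-1})$.

Multiplication by $e^{t_k\varphi}$ has norm at most $Ce^{(c+1)t_k}$ on $H^{-m}(\Omega)$, and at most $e^{-\delta t_k}$ on $L^2(M_a)$. A second use of (11) gives
$$\|u_k\|_{L^2(M_a)}\le Ce^{-\delta t}e^{-(\delta-\kappa\sigma)k},$$
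$$\|u_k\|_{-m}+\|F_k-f\|_{-m}\le Ct_k^{2m}e^{(c+1)t_k}e^{-\kappa(m-\sigma)k}.$$
Both bounds are summable in $k$. So $u=\sum u_k$ converges in $H^{-m}(\Omega)$ and satisfies $Du=\lim F_k=f$. Moreover $\|u\|_{L^2(M_a)}\le Ce^{-\delta t}$, which is less than $\epsilon$ for large $t$. ∎

To finish the proof, choose regular values $c_1<c_2<\dots$ tending to $\infty$, and write $\Omega_j=M_{c_j}$. Let $f\in\mathcal F(M,E^q)$ be closed. Its restriction to $\Omega_j$ lies in $C^\infty(\overline{\Omega_j})$, $H^s(\Omega_j)$ or $H^{-\infty}(\Omega_j)$, according as $\mathcal F$ is $C^\infty$, $H^s_{\rm loc}$ or $\mathcal D'$. By Theorem B, $Du=f$ has a solution on $\Omega_j$ in the same space.

We choose such solutions $u_j$ on $\Omega_{j+1}$ inductively. Given $u_j$, take any such solution $u'$ on $\Omega_{j+2}$. Apply Lemma 8 to the closed form $v=u_j-u'$ on $\Omega_{j+1}$, and set $u_{j+1}=u'+\tilde v$. We can arrange that $u_{j+1}-u_j$ has norm at most $2^{-j}$ in $H^j(\Omega_j)$, $H^s(\Omega_j)$ or $L^2(\Omega_j)$, respectively. Then $u_j$ converges on every relatively compact open set to some $u\in\mathcal F(M,E^{q-1})$, and $Du=f$. ∎

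## 7. Proof of Corollary D

Take $A=\mathcal V$, with $\rho$ the inclusion and $D$ the Treves complex. Choose coordinates centred at the given point, numbered so that $\mathcal V$ has a frame
$$L_j=\partial_j+\sum_{l>r}a_j^l\partial_l,\qquad1\le j\le r.$$
The brackets $[L_j,L_k]$ lie in $\mathcal V$ and have no $\partial_1,\dots,\partial_r$ components, so they vanish.

For $\varphi=|x|^2$ we have $Q_\varphi(\zeta)=2|\sum\zeta_jL_j|^2$ at the origin. So $Q_\varphi$ is positive definite on the closure of every sufficiently small ball $B=\{|x|<\delta\}$. By (1), $-\log(\delta^2-|x|^2)$ is an exhaustion of $B$ with positive definite Hessian. Theorem A gives the exactness statement. Proposition 6 and (∗) apply to $B$ with $q=1$.

It remains to find $n-r$ smooth solutions of $DZ=0$ with independent differentials at $0$. Write $x'=(x_1,\dots,x_r)$. For $l>r$, the series
$$\sum_{\beta\in\mathbb N^r}\frac{(-x')^\beta}{\beta!}L^\beta x_l$$
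defines a formal power series at $0$. Each $L_j$ annihilates it, since the $L_j$ commute and $L_jx_i=\delta_{ij}$ for $i\le r$. By Borel's theorem it is the Taylor series of a smooth function $z_l$. Thus $Dz_l$ is flat at $0$, and the covectors $dz_l(0)=dx_l-\sum_ja_j^l(0)dx_j$ are independent.

Fix an integer $s>n/2+1$, and put $u_t=G_tDz_l$, with $m=s$. Flatness gives $\|e^{-t|x|^2}Dz_l\|_s=O(t^{-N})$ for every $N$. By (11), $e^{-t|x|^2}u_t\to0$ in $H^s(B)$, hence in $C^1$. Therefore $du_t(0)\to0$.

The functions $z_l-u_t$ are closed and lie in $H^s(B)$. By (∗), $dz_l(0)$ belongs to the closure of
$$\{dZ(0):Z\in C^\infty(\overline B),\ DZ=0\}.$$
This set is a linear subspace of a finite dimensional space, so it is closed. Hence it contains $dz_l(0)$ for every $l>r$. ∎

## 8. An example, and the limits of the results

**Non-constant rank.** Let $X_1,\dots,X_r$ be commuting smooth real vector fields on a compact manifold $N$. The fields $\partial_{y_j}+iX_j$ on $\mathbb R^r\times N$ span an involutive bundle $\mathcal V$ satisfying (H), and $|y|^2$ is a $1$-convex exhaustion. The rank of $\mathcal V+\overline{\mathcal V}$ jumps wherever the dimension of the orbits does. Theorem A applies whatever the dynamics of the $X_j$.

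**No derivative can be gained in general.** Take $D=\partial_1$ on $\mathbb R^2$ and $f=f_1(x_1)f_2(x_2)$, with $0\ne f_1\in C_c^\infty$ and $f_2\in H^s_{\rm loc}\setminus H^{s+\epsilon}_{\rm loc}$. Pairing $\partial_1u=f$ with a test function of $x_1$ shows that $u\notin H^{s+\epsilon}_{\rm loc}$.

**Condition (H) cannot be replaced by pointwise vanishing of the Levi form.** For $L=\partial_1+ix_1^3\partial_2$, the bracket $[L,\bar L]$ lies in the span of $L$ and $\bar L$ at each point. But $L$ violates condition (P) and is not locally solvable at $0$ [NT]. So "vanishing Levi form" in [JYY, Corollary 3.2(i)] must be understood as (H).

**Some boundary regularity is needed in Corollary C.** On the Hartogs triangle, which is pseudoconvex but not Lipschitz, $\bar\partial$ is not solvable in $C^\infty(\overline\Omega)$ [CC].
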